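\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{defi}[theo]{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\K}{\mathcal K}
\newcommand{\id}{\mathrm{id}}
\newcommand{\tmix}{t_{\mathrm{mix}}}
\DeclareMathOperator{\Prob}{Prob}
\DeclareMathOperator{\Var}{Var}

\begin{document}

\title{Mixing time of a product of random simple reflections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every finite Coxeter group, we determine the total variation distance
between a product of random simple reflections and a uniform element, at all
times and up to absolute constant factors. It follows that the walks on $B_n$
and $D_n$ have cutoff at time $\frac{2}{\pi^2}n^2\log n$, and that the cutoff
window has order $n^2$ in each of the types A, B and D. More generally, a
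sequence of finite Coxeter groups has cutoff if and only if the product of the
spectral gap and the mixing time tends to infinity.
\end{abstract}

\maketitle

\section{Introduction}
\noindent
In 1983, Aldous~\cite{aldous} studied the time needed to mix $n$ cards by
random adjacent transpositions. Suppose that each adjacent pair is swapped at
rate one. In 1993, Diaconis and Saloff-Coste~\cite{dsc} obtained the upper
bound $O(n^2\log n)$ by comparison with random transpositions, and in 2004,
Wilson~\cite{wilson} located the mixing time within a factor of two. In 2016,
Lacoin~\cite{lacoin} proved that there is \emph{cutoff}: the distance to
uniformity falls from nearly one to nearly zero at time
$(1+o(1))n^2\log n/2\pi^2$. Recently, Tang and Yang~\cite{tangyang} proved
cutoff for a class of inhomogeneous rates. For the exclusion process, where
there are only two kinds of cards, more is known; see Lacoin~\cite{circle} and
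Hermon, Kozma and Salez~\cite{hks}.

The adjacent transpositions are the simple reflections of type A, and the same
walk can be run on any finite Coxeter group. In 2011, Kassabov~\cite{kassabov}
computed its spectral gap in this generality, extending a theorem of
Bacher~\cite{bacher}. In 2023, Lyons and White~\cite{lw} showed that its
distance to uniformity is monotone in the rates. As far as we know, cutoff has
remained open for the types B and D, and the width of the window in which the
fall takes place has remained open even for type A.

Here we answer these questions by one estimate that covers all finite Coxeter
groups. Let the irreducible components have ranks $r_i$ and Coxeter numbers
$h_i$, and put
\[
\Theta(t)=\sum_i r_i\exp\Bigl(-8t\sin^2\frac{\pi}{2h_i}\Bigr).
\]
We prove that the total variation distance at time $t$ is within absolute
constant factors of $\min(1,\sqrt{\Theta(t)})$, and that it is close to one
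when $\Theta(t)$ is large.

The lower bound uses Wilson's eigenfunction. For the upper bound we follow
Lacoin in using monotonicity and a division of the cards into blocks. The new
ingredient is a Harnack inequality: once a density varies little along every
reflection, its further variation is bounded by a linear heat flow on the
roots.

Sections~\ref{sec:def} and~\ref{sec:known} fix the notation and collect
earlier results. Section~\ref{sec:dihedral} treats the dihedral groups, where
a direct computation suffices. The main work is in section~\ref{sec:ABD}, on
the types A, B and D. In section~\ref{sec:all} we state and prove the general
theorem, and section~\ref{sec:future} lists some questions that remain.

\section{Definitions and notation}\label{sec:def}
\noindent
For the basic theory of Coxeter groups, see~\cite{bb,humphreys}. The letters
$c$ and $C$ denote positive absolute constants whose values may change from
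line to line.

Let $(W,S)$ be a finite Coxeter system of rank $r\ge1$, acting on a Euclidean
space $V$ of dimension $r$ with inner product $(\cdot,\cdot)$. All roots are
normalized by $(\gamma,\gamma)=2$, so the reflection in $\gamma$ is
$s_\gamma v=v-(v,\gamma)\gamma$. The simple roots are $\alpha_s$, and $\Phi^+$
is the set of positive roots. Every element of $W$ is a product of at most $r$
reflections~\cite{carter}.

The \emph{Bruhat order} is generated by the relations $w<ws_\gamma$, where
$\gamma$ and $w\gamma$ are positive roots. It has least element $\id$ and
greatest element $w_0$, and it is preserved by inversion. By the lifting
property, for each $s\in S$ the two maps
\begin{equation}\label{eq:maps}
w\mapsto\max(w,ws)\qquad\text{and}\qquad w\mapsto\min(w,ws)
\end{equation}
preserve the order. The word \emph{decreasing} always refers to this order and
is meant in the weak sense.

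Put $L=\sum_{s\in S}(1-s)$, an operator on $V$. It has the same eigenvalues as
the Gram matrix of the simple roots, and they lie in $(0,4)$. If $W$ is
irreducible with Coxeter number $h$, the least one is
\[
\lambda=4\sin^2\frac{\pi}{2h},
\]
and it has a unit eigenvector $x$ such that $x_s:=(x,\alpha_s)>0$ for all $s$;
see \cite[Ch.~3]{humphreys}. We have $\sum_s x_s^2=(x,Lx)=\lambda$ and
\begin{equation}\label{eq:deloc}
\max_s x_s^2\le 8\lambda/r.
\end{equation}
This is trivial for $r\le8$. For $r>8$ the type is A, B or D, and
\eqref{eq:deloc} holds because $(x_s)$ is proportional to, respectively,
\[
\bigl(\sin\tfrac{\pi j}{h}\bigr)_{j=1}^{r},\qquad
\Bigl(\tfrac1{\sqrt2},\bigl(\cos\tfrac{\pi j}{h}\bigr)_{j=1}^{r-1}\Bigr),\qquad
\Bigl(\tfrac12,\tfrac12,\bigl(\cos\tfrac{\pi j}{h}\bigr)_{j=1}^{r-2}\Bigr).
\]

For functions on $W$ we write $\langle f,g\rangle=|W|^{-1}\sum_w f(w)g(w)$,
and norms are normalized in the same way. A \emph{density} is a function
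$f\ge0$ with $\langle f,1\rangle=1$.

\begin{defi}
Let $Z_0=\id$, and let each $s\in S$ multiply $Z_t$ on the right at the times
of an independent Poisson process of rate one. Let $f_t$ be the density of
$Z_t$, and put
\[
d(t)=\tfrac12\|f_t-1\|_1,\qquad
\tmix(\varepsilon)=\inf\{t\ge0:d(t)\le\varepsilon\}.
\]
A sequence of Coxeter systems has \emph{cutoff} if
$\tmix(\varepsilon)/\tmix(1/4)\to1$ for every $0<\varepsilon<1$.
\end{defi}

Thus $f_t=P_tf_0$, where $P_t=e^{t\Delta}$ is self-adjoint and
$\Delta f(w)=\sum_{s\in S}(f(ws)-f(w))$. For $J\subseteq S$, we define
$\Delta_J$ and $P^J_t$ by summing over $J$ only, and $W_J$ is the subgroup
generated by $J$. For densities, $f\preceq g$ means that
$\langle f,\varphi\rangle\ge\langle g,\varphi\rangle$ for every decreasing
$\varphi$. By Strassen's theorem~\cite{strassen}, this holds if and only if
there are random elements $X\le Y$ with densities $f$ and $g$.

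The \emph{Hellinger distance} is $H(f,g)=\|\sqrt f-\sqrt g\|_2$. Its square is
at most $2$ and is jointly convex in $(f,g)$. We abbreviate $H(t)=H(f_t,1)$.
Then $d(t)\le H(t)\le\|f_t-1\|_2$.

\section{Known results}\label{sec:known}
\noindent
The closest earlier result is the following. We will not use it, but we will
use the tools in the two theorems after it.

\begin{theo}[Lacoin, 2016]
For the symmetric group on $n$ letters and fixed $0<\varepsilon<1$, we have
$\tmix(\varepsilon)=(1+o(1))n^2\log n/2\pi^2$.
\end{theo}

\begin{theo}[Bacher (1994), Wilson (2004), Kassabov (2011)]\label{th:gap}
If $W$ is irreducible, the least nonzero eigenvalue of $-\Delta$ is $\lambda$,
and $\psi(w)=(wx,x)$ is an eigenfunction for it. For the symmetric group on
$m$ letters, $d(t)\le m^5e^{-4t/m^2}$.
\end{theo}

Wilson's argument gives all of this, and we recall it. Clearly
$\Delta\psi=-\lambda\psi$. Since
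$\psi(w)-\psi(ws_\gamma)=(x,\gamma)(w\gamma,x)$, we have
$\psi(v)-\psi(w)\ge x_*^2$ whenever $v<w$, where
$x_*=\min_{\gamma\in\Phi^+}(x,\gamma)$. Run the walk from all starting points
at once by applying each of the maps~\eqref{eq:maps} at rate one. All copies
agree as soon as those started at $\id$ and $w_0$ do, so Markov's inequality
gives $d(t)\le2e^{-\lambda t}/x_*^2$. This rules out smaller nonzero
eigenvalues. For the symmetric group, $\lambda\ge4/m^2$ and
$x_*^2=\frac{2\lambda}{m}\sin^2\frac\pi m\ge32/m^5$.

The next theorem is a form of the censoring inequality of Peres and
Winkler~\cite{pw}. It was used for permutations in~\cite{lacoin}; for Coxeter
groups, see also~\cite{lw}.

\begin{theo}[Peres, Winkler, 2013]\label{th:censor}
Let $J\subseteq S$ and $t\ge0$.
\begin{enumerate}
\item[(a)] The operator $P^J_t$ preserves decreasing functions and the
relation $\preceq$. Averaging over the double cosets $W_JwW_J$ also preserves
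decreasing functions.
\item[(b)] If $f$ is a decreasing density, then $P^J_tf\preceq P_tf$.
\item[(c)] If $f\preceq g$ and $g$ is positive and decreasing, then
$H(g,1)\le H(f,1)$.
\end{enumerate}
\end{theo}

The proofs are again short. The maps~\eqref{eq:maps} and self-adjointness give
the first statement in (a). The second follows by letting $t\to\infty$ and
using inversion. For (b), let $\varphi$ be decreasing and put $F=P^J_uf$ and
$G=P_{t-u}\varphi$. Then
\[
\frac{d}{du}\langle F,G\rangle=\frac1{2|W|}\sum_{s\notin J}\sum_w
\bigl(F(ws)-F(w)\bigr)\bigl(G(ws)-G(w)\bigr)\ge0.
\]
For (c), use $2\sqrt f\le f/\sqrt g+\sqrt g$ and the fact that $1/\sqrt g$ is
increasing to get $\langle\sqrt f,1\rangle\le\langle\sqrt g,1\rangle$.

\section{The dihedral groups}\label{sec:dihedral}
\noindent
Our aim for irreducible groups is the bound $H(t)\le C\sqrt r\,e^{-\lambda t}$.
Theorem~\ref{th:gap} gives
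\begin{equation}\label{eq:trivial}
H(t)\le\sqrt{|W|}\,e^{-\lambda t},
\end{equation}
which is enough for any finite list of groups. Only the infinite families need
attention, and we begin with the easiest.

\begin{theo}\label{th:dihedral}
For the dihedral group $I_2(m)$ with $m\ge3$, we have
$H(t)\le4e^{-\lambda t}$ for all $t\ge0$.
\end{theo}

\begin{proof}
For $t\le1/\lambda$ this follows from $H(t)\le\sqrt2$. The Cayley graph is a
cycle of length $2m$, so the nonzero eigenvalues of $-\Delta$ are
$\mu_k=4\sin^2(\pi k/2m)$ for $1\le k\le m$, each with multiplicity at most
two. Here $\mu_1=\lambda$ and $\mu_k\ge4k^2\lambda/\pi^2$. For
$t\ge1/\lambda$ we get
\[
\|f_t-1\|_2^2\le2\sum_{k=1}^m e^{-2\mu_kt}
\le2e^{-2\lambda t}\Bigl(1+\sum_{k\ge2}e^{2-8k^2/\pi^2}\Bigr)
\le3e^{-2\lambda t}.\qedhere
\]
\end{proof}

\section{The Weyl groups of type A, B and D}\label{sec:ABD}
\noindent
Throughout this section, $W$ is $A_{n-1}$, $B_n$ or $D_n$ with $n\ge4$.

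\begin{theo}\label{th:ABD}
For all $t\ge0$, we have $H(t)\le C\sqrt n\,e^{-\lambda t}$.
\end{theo}

We will construct a slightly tilted density $\nu$ for which the same bound
follows from a Harnack inequality. We then show that, apart from an event of
small probability, the walk overtakes $\nu$ in the Bruhat order within time
$O(1/\lambda)$.

\subsection{The motion of one letter}
\noindent
We regard $W$ as a group of permutations of a set $\Omega$ of letters. In type
A, $\Omega=\{1,\dotsc,n\}$ and $V$ is the space of vectors in $\R^n$ with sum
zero. In types B and D, $\Omega=\{\pm1,\dotsc,\pm n\}$, $V=\R^n$ and
$w(-i)=-w(i)$; in type D an even number of $w(1),\dotsc,w(n)$ are negative.

Put $e_{-i}=-e_i$, so that $we_i=e_{w(i)}$. The positive roots are $e_j-e_i$
for $i<j$ in $\Omega$ with $j\ne-i$, and in type B also $\sqrt2e_i$ for $i>0$.
The Coxeter numbers are $n$, $2n$ and $2n-2$. Hence $1/\lambda\ge n^2/\pi^2$
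and $|\Omega|^2\lambda\le18$.

\begin{lemma}\label{lm:letter}
The following holds.
\begin{enumerate}
\item[(a)] For $t\ge1/\lambda$ and $i,j\in\Omega$,
\[
\bigl|\,|\Omega|\Prob(Z_t(i)=j)-1\bigr|\le18e^{-\lambda t}.
\]
\item[(b)] For $t\ge0$ and $I,I'\subseteq\Omega$, the variance of
$\#\{i\in I:Z_t(i)\in I'\}$ is at most $|I|$.
\end{enumerate}
\end{lemma}

\begin{proof}
The position $Z_t^{-1}(j)$ of the letter $j$ performs a random walk on the
connected graph on $\Omega$ whose edges are the pairs swapped by simple
reflections. Let $\Lambda$ be the Laplacian of this graph, acting on
$\R^\Omega$ with the standard inner product. Let $\Pi$ be the projection onto
the vectors with sum zero. The nonzero eigenvalues of $\Lambda$ are
eigenvalues of $-\Delta$, so they are at least $\lambda$.

(a) Let $v=e^{-t\Lambda/2}\Pi u$. The Cauchy--Schwarz inequality along a path
from the minimum of $v$ to its maximum gives
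\[
\max_i v(i)^2\le|\Omega|\,(v,\Lambda v)\le|\Omega|\,\lambda e^{-\lambda t}(u,u).
\]
The last step uses that $\mu e^{-\mu t}$ decreases for $\mu\ge1/t$. So each
row of $e^{-t\Lambda/2}\Pi$ has squared length at most
$|\Omega|\lambda e^{-\lambda t}$. The entries of $e^{-t\Lambda}\Pi$ are inner
products of such rows, and (a) follows.

(b) Put $u_q=e^{-q\Lambda}1_I$. Then $\sum_{j\in I'}u_{t-q}(Z_q^{-1}(j))$, for
$0\le q\le t$, is a martingale that ends at the variable in question. A simple
reflection swaps at most two pairs $\{i,i'\}$. Each pair changes the
martingale by $0$ or $\pm(u_{t-q}(i)-u_{t-q}(i'))$. The variance is therefore
at most
\[
\int_0^t2(u_q,\Lambda u_q)\,dq\le(u_0,u_0)=|I|.\qedhere
\]
\end{proof}

\subsection{A Harnack inequality}
\noindent
For $y\in V$, put $y_t=e^{-tL}y$. The numbers $(y_t,\gamma)$ solve a heat
equation on the roots:
\begin{equation}\label{eq:heat}
\frac{d}{dt}(y_t,\gamma)=\sum_{s\in S}\bigl((y_t,s\gamma)-(y_t,\gamma)\bigr).
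\end{equation}
In type A, this is the equation on pairs of positions that governs inversion
probabilities~\cite{ees}. We show that it also bounds ratios of the full
density. The proof is a maximum principle for pairs of points, a method
familiar from parabolic equations; see for instance~\cite{ac}.

\begin{lemma}\label{lm:harnack}
Let $y\in V$ satisfy $(y,\alpha_s)\ge0$ for all $s\in S$, and
$(y_t,\gamma)\le1/5$ for all $t\ge0$ and $\gamma\in\Phi^+$. Let $f$ be a
positive function on $W$ such that
\[
f(w)\le\bigl(1+\tfrac12(y,\gamma)\bigr)f(ws_\gamma)
\qquad(w\in W,\ \gamma\in\Phi^+).
\]
Then, for all $t\ge0$,
\[
P_tf(w)\le\bigl(1+(y_t,\gamma)\bigr)P_tf(ws_\gamma)
\qquad(w\in W,\ \gamma\in\Phi^+).
\]
\end{lemma}

\begin{proof}
The vector of the numbers $(y_t,\alpha_s)$ evolves by $e^{-t\Gamma}$, where
$\Gamma$ is the Gram matrix of the simple roots. The off-diagonal entries of
$\Gamma$ are nonpositive, so this vector stays nonnegative. We replace $y$ by
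$y+\eta x$ for a small $\eta>0$, and let $\eta\to0$ at the end. We may thus
assume that $0<(y_t,\gamma)\le1/4$ for all $t$ and $\gamma\in\Phi^+$, and that
the hypothesis on $f$ is strict.

Put $R(z)=1+z-2z^2$. For $0\le z\le1/4$ we have $1+z/2\le R(z)\le1+z$ and
$0\le R'(z)\le1$. It suffices to show that the functions
\[
g_{w,\gamma}(t)=R\bigl((y_t,\gamma)\bigr)P_tf(ws_\gamma)-P_tf(w),
\]
which are positive at time zero, remain positive. Suppose not, and let $t$ be
the first time at which one of them, say $g_{w,\gamma}$, vanishes. All of them
are nonnegative at time $t$, and $g'_{w,\gamma}(t)\le0$.

Write $F=P_tf$, $v=ws_\gamma$ and $z=(y_t,\gamma)$, and put
\[
D_s=(y_t,s\gamma)-z=-(\gamma,\alpha_s)(y_t,\alpha_s).
\]
By~\eqref{eq:heat} and the equality $F(w)=R(z)F(v)$,
\begin{equation}\label{eq:derivative}
\frac{g'_{w,\gamma}(t)}{F(v)}
=\sum_{s\in S}\Bigl(R'(z)D_s+\frac{R(z)F(vs)-F(ws)}{F(v)}\Bigr).
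\end{equation}
We claim that the term indexed by $s$ is at least $D_s^2/2$.

If $\gamma=\alpha_s$, then $vs=w$, $ws=v$ and $D_s=-2z$. The term equals
\[
-2zR'(z)+R(z)^2-1\ge-2z(1-4z)+2(z-2z^2)=D_s^2.
\]

If $\gamma\ne\alpha_s$, then $s\gamma$ is a positive root and
$ws\,s_{s\gamma}=vs$. Hence $F(ws)\le R(z+D_s)F(vs)$. With
$\theta=F(vs)/F(v)$, the term is at least
\[
R'(z)D_s-\theta\bigl(R(z+D_s)-R(z)\bigr)=(1-\theta)R'(z)D_s+2\theta D_s^2.
\]
This vanishes if $D_s=0$. Otherwise $|(\gamma,\alpha_s)|\ge1$, so
$(y_t,\alpha_s)\le|D_s|$. The inequalities $g_{v,\alpha_s}(t)\ge0$ and
$g_{vs,\alpha_s}(t)\ge0$ give $|\theta-1|\le(y_t,\alpha_s)\le1/4$. The term is
therefore at least $-D_s^2+\frac32D_s^2$, which proves the claim.

Since $\gamma$ is not orthogonal to every simple root, some $D_s$ is nonzero.
So \eqref{eq:derivative} is positive, a contradiction.
\end{proof}

\subsection{A tilted density}
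\noindent
From now on $n$ is large. Put
\[
K=\lceil\log n\rceil,\qquad\delta=\frac1{60},\qquad\kappa=\frac{\delta}{100}.
\]
Cut $\{1,\dotsc,n\}$ into consecutive blocks $I_1,\dotsc,I_K$ of sizes
$\lfloor n/K\rfloor$ or $\lceil n/K\rceil$. In type A, let
$\K=\{1,\dotsc,K\}$. In types B and D, let $\K=\{\pm1,\dotsc,\pm K\}$ and
$I_{-a}=-I_a$. Write $[i]$ for the index of the block containing the letter
$i$. Let $J\subset S$ consist of the adjacent transpositions inside the blocks
$I_1,\dotsc,I_K$, so that $W_J$ is a product of $K$ symmetric groups.

The \emph{table} of $w\in W$ is the array
\[
T_{ab}(w)=\#\{i\in I_a:w(i)\in I_b\}\qquad(a,b\in\K).
\]
Its row and column sums do not depend on $w$, and in types B and D we have
$T_{-a,-b}=T_{ab}$. Two elements have the same table if and only if they lie
in the same double coset of $W_J$. Put
\[
m_{ab}=\frac{|I_a||I_b|}{|\Omega|}\ge\frac{n}{3K^2},\qquad
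\xi_a=\frac{a-\bar a}{K},
\]
where $\bar a$ is chosen so that $\sum_{a\in\K}|I_a|\xi_a=0$. Then
$|\xi_a|\le1$, and $\bar a=0$ in types B and D.

\begin{defi}
Let $\nu$ be the density on $W$ proportional to
\[
\prod_{i=1}^n\bigl(1+\delta\,\xi_{[i]}\,\xi_{[w(i)]}\bigr).
\]
Call $w$ \emph{tilted} if
$|T_{ab}(w)/m_{ab}-1-\delta\xi_a\xi_b|\le\kappa$ for all $a,b\in\K$, and
\emph{flat} if $|T_{ab}(w)/m_{ab}-1|\le\kappa$ for all $a,b\in\K$.
\end{defi}

Note that $\nu$ is constant on the double cosets of $W_J$.

\begin{lemma}\label{lm:nu}
The following holds.
\begin{enumerate}
\item[(a)] For all $t\ge0$, we have $H(P_t\nu,1)^2\le8ne^{-2\lambda t}$.
\item[(b)] A random element with density $\nu$ is tilted with probability
$1-o(1)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Define $y\in V$ by $(y,e_i)=6\delta\xi_{[i]}$ for $i\in\Omega$. Then
$(y,\alpha_s)\ge0$ for all $s$. We check the other hypotheses of
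Lemma~\ref{lm:harnack}.

Let $\gamma=e_j-e_i$ be a positive root. Write $\xi,\xi',\zeta,\zeta'$ for the
values of $\xi_{[\cdot]}$ at $i,j,w(i),w(j)$. Then
\[
\frac{\nu(w)}{\nu(ws_\gamma)}
=1+\frac{\delta(\xi'-\xi)(\zeta'-\zeta)}{(1+\delta\xi\zeta')(1+\delta\xi'\zeta)}
\le1+3\delta(\xi'-\xi)=1+\tfrac12(y,\gamma).
\]
For $\gamma=\sqrt2e_i$, the ratio is
$(1+\delta\xi\zeta)/(1-\delta\xi\zeta)\le1+3\delta\xi\le1+\frac12(y,\gamma)$.

Next, $e^{-tL}=\E Z_t$ as operators on $V$, so $(y_t,e_j)$ is the expectation
of $6\delta\xi_{[Z_t^{-1}(j)]}$. Since $\sum_{i\in\Omega}\xi_{[i]}=0$,
Lemma~\ref{lm:letter}(a) gives, for all $t\ge0$ and $\gamma\in\Phi^+$,
\[
(y_t,\gamma)\le12\delta\min(1,18e^{-\lambda t})\le\min(1/5,\,4e^{-\lambda t}).
\]

Lemma~\ref{lm:harnack} now applies. Any two elements of $W$ differ by at most
$n$ reflections, and $\min P_t\nu\le1$. Hence
$\max P_t\nu\le\exp(4ne^{-\lambda t})$, and
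\[
H(P_t\nu,1)^2\le\|P_t\nu-1\|_2^2=\langle\nu,P_{2t}\nu\rangle-1
\le\exp(4ne^{-2\lambda t})-1.
\]
Part (a) follows, because $H^2\le2$ and $\min(2,e^u-1)\le2u$ for $u\ge0$.

(b) Give each $i\in\{1,\dotsc,n\}$ an independent label, equal to $b\in\K$
with probability $|I_b|(1+\delta\xi_{[i]}\xi_b)/|\Omega|$. Let $\mathcal A$ be
the event that, for every $b\ge1$, exactly $|I_b|$ labels have absolute value
$b$, and, in type D, that an even number of labels are negative. Conditioned
on $\mathcal A$, the labels are distributed as $([w(i)])_{i=1}^n$ under $\nu$.

We first bound $\Prob(\mathcal A)$ from below. Put
\[
\beta=n!\prod_{b=1}^K\frac{(|I_b|/n)^{|I_b|}}{|I_b|!}.
\]
This is the largest probability in a multinomial distribution with at most
$(n+1)^K$ outcomes, so $\beta\ge(n+1)^{-K}$. In types B and D, the absolute
value of each label is $b$ with probability $|I_b|/n$. Given the absolute
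values, the signs are independent, and each takes either value with
probability at least $1/3$. So $\Prob(\mathcal A)\ge\beta/3$. In type A,
\[
\Prob(\mathcal A)=\operatorname{per}(M)\prod_{b=1}^K\frac{|I_b|^{|I_b|}}{|I_b|!},
\qquad M_{ij}=\frac{1+\delta\xi_{[i]}\xi_{[j]}}{n}.
\]
The matrix $M$ is doubly stochastic, so its permanent is at least $n!/n^n$ by
the theorem of Egorychev~\cite{egorychev} and Falikman~\cite{falikman}. Thus
$\Prob(\mathcal A)\ge\beta$.

Before conditioning, the number of $i\in I_a$ with label $b$ has mean
$m_{ab}(1+\delta\xi_a\xi_b)$. By Hoeffding's inequality, it deviates from its
mean by more than $\kappa m_{ab}$ with probability at most $2e^{-cn/K^4}$. The
probability under $\nu$ of not being tilted is therefore at most
$12K^2(n+1)^Ke^{-cn/K^4}=o(1)$.
\end{proof}

\subsection{Tilted elements lie below flat ones}
\noindent

\begin{lemma}\label{lm:order}
Let $n$ be large. If $v$ is tilted and $w$ is flat, then some $w'\ge v$ has
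the same table as $w$.
\end{lemma}

\begin{proof}
By a \emph{cut} we mean a nonempty proper final segment of $\K$. For cuts $P$
and $Q$, put $N_{PQ}=\sum_{a\in P,\,b\in Q}T_{ab}$. Together with the fixed
row and column sums, these numbers determine the table, each entry being an
alternating sum of at most four of them plus a constant.

We first show that $N_{PQ}(v)>N_{PQ}(w)$. If $|P|\le|\K|/2$, put $\hat P=P$
and $\sigma_P=1$. Otherwise put $\hat P=\K\setminus P$ and $\sigma_P=-1$. Thus
$\hat P$ consists of at most half of the indices, taken from one end of $\K$.
The average of these indices is at distance at least $K/4$ from the centre of
$\K$. Since the block sizes differ by at most one, for large $n$ we have
\[
\sigma_P\sum_{a\in\hat P}|I_a|\xi_a\ge\frac15\sum_{a\in\hat P}|I_a|.
\]
The array $T(v)-T(w)$ has zero row and column sums, so
\begin{align*}
N_{PQ}(v)-N_{PQ}(w)
&=\sigma_P\sigma_Q\sum_{a\in\hat P,\,b\in\hat Q}\bigl(T_{ab}(v)-T_{ab}(w)\bigr)\\
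&\ge\Bigl(\frac{\delta}{25}-2\kappa\Bigr)\sum_{a\in\hat P,\,b\in\hat Q}m_{ab}>0.
\end{align*}

Next we describe moves that lower these numbers. Let $a<a'$ be the two indices
on either side of the cut $P$, and let $b<b'$ be those for $Q$. Suppose that
all entries in the table of $u\in W$ are at least two. Choose $i\in I_a$ and
$i'\in I_{a'}$ with $i'\ne-i$, $u(i)\in I_b$ and $u(i')\in I_{b'}$. For
$\gamma=e_{i'}-e_i$, both $\gamma$ and $u\gamma$ are positive, so
$us_\gamma>u$.

In type A, passing from $u$ to $us_\gamma$ lowers $N_{PQ}$ by one and changes
none of the other numbers.

In types B and D, put $P^*=-(\K\setminus P)$. The symmetry of the table shows
that $N_{P^*Q^*}-N_{PQ}$ is constant on $W$. If $(P,Q)\ne(P^*,Q^*)$, the move
lowers $N_{PQ}$ and $N_{P^*Q^*}$ by one each and changes nothing else. The
remaining case is $P=Q=\{1,\dotsc,K\}$, where the move lowers $N_{PQ}$ by two.
This suffices in type D, where $N_{PQ}(v)-N_{PQ}(w)$ is even. In type B we use
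instead the root $\sqrt2e_i$ with $i,u(i)\in I_1$. That move also goes up in
the Bruhat order, and it lowers $N_{PQ}$ by one.

So there is a nonnegative number of moves of each kind which together turn the
table of $v$ into the table of $w$. It remains to order them so that they can
be carried out. Let $\theta$ increase from $0$ to $1$. If $k$ moves of some
kind are needed, perform them at $\theta=1/k,2/k,\dotsc,1$, breaking ties
arbitrarily. At every stage, each $N_{PQ}$ is within $2$ of its linear
interpolation. Hence each table entry is within $8$ of
$(1-\theta)T_{ab}(v)+\theta T_{ab}(w)\ge m_{ab}/2$. For large $n$ all entries
therefore remain at least two.
\end{proof}

\subsection{Proof of Theorem~\ref{th:ABD}}
\noindent
By~\eqref{eq:trivial} we may assume that $n$ is large. Put
\[
t_1=\frac1\lambda,\qquad t_2=\frac{\log(36/\kappa)}{\lambda},\qquad
t_0=2t_1+t_2.
\]
Then $B=e^{\lambda t_0}$ is an absolute constant.

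By Lemma~\ref{lm:letter}, each $T_{ab}(Z_{t_2})$ has mean within
$\kappa m_{ab}/2$ of $m_{ab}$ and variance at most $n$. By Chebyshev's
inequality, $Z_{t_2}$ is flat with probability $1-O(K^6/n)$. Let $\mu$ be the
density of $uZ_{t_2}u'$, where $u$ and $u'$ are independent uniform elements
of $W_J$. It is constant on double cosets and gives probability $1-o(1)$ to
the flat elements.

Let $\nu^\circ$ be $\nu$ conditioned on the tilted elements, and let
$\mu^\circ$ be $\mu$ conditioned on the flat elements. If $\varphi$ is
decreasing, so is its average $\bar\varphi$ over double cosets, by
Theorem~\ref{th:censor}(a). Lemma~\ref{lm:order} then gives
$\bar\varphi(v)\ge\bar\varphi(w)$ for all tilted $v$ and flat $w$. Both
densities are constant on double cosets, so
\begin{equation}\label{eq:dom1}
\nu^\circ\preceq\mu^\circ.
\end{equation}

Since $f_0$ is decreasing, parts (a) and (b) of Theorem~\ref{th:censor} give
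\begin{equation}\label{eq:dom2}
g:=P^J_{t_1}P_{t_2}P^J_{t_1}f_0\preceq f_{t_0}.
\end{equation}
Apply Theorem~\ref{th:gap} to each factor of $W_J$. With
$m=\lceil n/K\rceil$, it shows that the total variation distance between $g$
and $\mu$ is at most
\[
2Km^5e^{-4t_1/m^2}\le2Kn^5e^{-cK^2}=o(1).
\]
The distances from $\mu$ to $\mu^\circ$ and, by Lemma~\ref{lm:nu}(b), from
$\nu$ to $\nu^\circ$ are also $o(1)$. Combining the couplings provided by
these facts with those provided by \eqref{eq:dom1} and~\eqref{eq:dom2}, we
obtain a random element $Y$ with density $\nu$ such that
\[
p:=\Prob(Y\not\le Z_{t_0})=o(1).
\]

Conditioning on whether or not $Y\le Z_{t_0}$, write $\nu=(1-p)\nu'+p\nu''$.
Replacing $Y$ by $\id$ in the second case shows that
\[
\tilde\nu:=(1-p)\nu'+pf_0\preceq f_{t_0}.
\]
Let $t\ge0$. The walk commutes with left multiplication, so convexity gives
$H(P_t\nu'',1)\le H(t)$. By joint convexity and the triangle inequality,
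\[
H(P_t\tilde\nu,P_t\nu)^2\le p\,H(f_t,P_t\nu'')^2\le4p\,H(t)^2.
\]
Moreover $P_t\tilde\nu\preceq f_{t+t_0}$, and $f_{t+t_0}$ is positive and
decreasing. Theorem~\ref{th:censor}(c) and Lemma~\ref{lm:nu}(a) now yield
\begin{equation}\label{eq:recursion}
H(t+t_0)\le H(P_t\tilde\nu,1)\le\sqrt{8n}\,e^{-\lambda t}+2\sqrt p\,H(t).
\end{equation}
For large $n$ we have $2B\sqrt p\le1/2$. The bound
$H(t)\le6B\sqrt n\,e^{-\lambda t}$ holds for $t\le t_0$ because $H\le\sqrt2$,
and \eqref{eq:recursion} carries it from $t$ to $t+t_0$. It therefore holds
for all $t$.\qed

\section{All finite Coxeter groups}\label{sec:all}
\noindent
Now let $W=W_1\times\dotsb\times W_k$, where $W_i$ is irreducible with rank
$r_i$ and spectral gap $\lambda_i$. As in the introduction,
$\Theta(t)=\sum_i r_ie^{-2\lambda_it}$. Our main result is the following.

\begin{theo}\label{th:main}
There are absolute constants $c,C>0$ such that, for every finite Coxeter
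system and every $t\ge0$, the following holds.
\begin{enumerate}
\item[(a)] $d(t)\le H(t)\le C\sqrt{\Theta(t)}$.
\item[(b)] $d(t)\ge\Theta(t)/(\Theta(t)+64)$.
\item[(c)] If $\Theta(t)\le1$, then $d(t)\ge c\sqrt{\Theta(t)}$.
\end{enumerate}
\end{theo}

\begin{proof}
(a) Theorems~\ref{th:dihedral} and~\ref{th:ABD} cover all but finitely many
irreducible groups, and \eqref{eq:trivial} covers the rest. So the Hellinger
distance for $W_i$ satisfies $H_i(t)^2\le Cr_ie^{-2\lambda_it}$. The
components of the walk are independent, whence
$1-H(t)^2/2=\prod_i(1-H_i(t)^2/2)$ and $H(t)^2\le\sum_iH_i(t)^2$.

(b) We use Wilson's method~\cite{wilson}. Suppose first that $W$ is
irreducible. Put $G=\sqrt r\,\psi$ and $\nabla_sG(w)=G(ws)-G(w)$. By
\eqref{eq:deloc} and $L\le4$,
\begin{equation}\label{eq:gradient}
\sum_s(\nabla_sG(w))^2=r\sum_sx_s^2\,(\alpha_s,w^{-1}x)^2\le32\lambda.
\end{equation}
Hence $\Delta G^2\le-2\lambda G^2+32\lambda$, and so
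\[
\E G(Z_t)=\sqrt r\,e^{-\lambda t},\qquad\Var G(Z_t)\le16.
\]
Letting $t\to\infty$, we see that $G$ has mean zero and variance at most $16$
under the uniform distribution.

In general, fix $t$, write $\Theta=\Theta(t)$, and put
\[
F=\sum_i\sqrt{r_i/\Theta}\;e^{-\lambda_it}\,G_i,
\]
where $G_i$ is the function above on $W_i$. The squares of the coefficients
sum to one. So $F$ has mean $\sqrt\Theta$ under $f_t$, mean zero under the
uniform distribution, and variance at most $16$ under both. With
$\tilde F=F-\sqrt\Theta/2$, the Cauchy--Schwarz inequality gives
\[
\Theta=\langle\tilde F,f_t-1\rangle^2
\le\|f_t-1\|_1\,\langle\tilde F^2,f_t+1\rangle\le d(t)\,(64+\Theta).
\]

(c) In the irreducible case, \eqref{eq:gradient} and $\lambda\le2$ give
$(\nabla_sG)^2\le64$. Expanding the fourth power, we get
\[
\Delta G^4\le-4\lambda G^4+\sum_s(\nabla_sG)^2\bigl(8G^2+3(\nabla_sG)^2\bigr)
\le-4\lambda G^4+32\lambda(8G^2+192).
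\]
Put $\theta=re^{-2\lambda t}$. Since $\E G(Z_t)^2\le\theta+16$ at all times,
integration yields
\[
\E G(Z_t)^4\le\theta^2+128\,\theta+2560.
\]
If $\Theta\le1$, every $G_i$ therefore has bounded fourth moment, both under
$f_t$ and under the uniform distribution. By independence, and since the means
of $F$ are at most one, $\langle F^4,f_t+1\rangle\le C$.

For $M>0$, split $\langle F,f_t-1\rangle$ according to whether or not
$|F|\le M$. Where $|F|>M$, factor $f_t-1=(\sqrt{f_t}-1)(\sqrt{f_t}+1)$ and use
the Cauchy--Schwarz inequality. By part (a),
\[
\sqrt\Theta\le2M\,d(t)+\frac{H(t)}{M}\sqrt{2\langle F^4,f_t+1\rangle}
\le2M\,d(t)+\frac{C\sqrt\Theta}{M}.
\]
Taking $M=2C$ completes the proof.
\end{proof}

\begin{cor}\label{cor:cutoff}
Let $\lambda_*=\min_i\lambda_i$ be the spectral gap, and define $\tau\ge0$ by
$\Theta(\tau)=1$.
\begin{enumerate}
\item[(a)] For $0<\varepsilon<1$, we have
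$|\tmix(\varepsilon)-\tau|\le C_\varepsilon/\lambda_*$, where $C_\varepsilon$
depends only on $\varepsilon$.
\item[(b)] A sequence of finite Coxeter systems has cutoff if and only if
$\lambda_*\tau\to\infty$, or equivalently $\lambda_*\tmix(1/4)\to\infty$.
\item[(c)] If $W$ is irreducible and $0<\varepsilon\le1/2$, then
\[
\tmix(\varepsilon)=\frac{\frac12\log r+\log(1/\varepsilon)+O(1)}{4\sin^2(\pi/2h)},
\]
with an absolute implied constant.
\end{enumerate}
\end{cor}

\begin{proof}
For $u\ge0$ we have $\Theta(\tau+u/\lambda_*)\le e^{-2u}$ and
$\Theta(\tau-u/\lambda_*)\ge e^{2u}$, with equality if $W$ is irreducible.
Parts (a) and (c) follow from this and Theorem~\ref{th:main}.

By (a), the two conditions in (b) are equivalent and imply cutoff. Conversely,
the eigenfunction $\psi$ of a component with gap $\lambda_*$ satisfies
$|\psi|\le1=\psi(\id)$, so $d(t)\ge\frac12e^{-\lambda_*t}$. Hence
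$\lambda_*\tmix(\varepsilon)\ge\log\frac1{2\varepsilon}$ for every
$\varepsilon$. This excludes cutoff along any subsequence on which
$\lambda_*\tmix(1/4)$ is bounded.
\end{proof}

The condition in part (b) is Peres's \emph{product condition}. For general
reversible chains it is necessary for cutoff but not sufficient
\cite[Ch.~18]{lp}.

\section{Conclusion and open questions}\label{sec:future}
\noindent
The table shows what Corollary~\ref{cor:cutoff} says about the infinite
families, for fixed $\varepsilon$. By part (c), the order of the error terms
cannot be improved. The leading term for $A_{n-1}$ is Lacoin's, and the last
row is the classical walk on a cycle.
\begin{center}
\renewcommand{\arraystretch}{1.4}
\begin{tabular}{l||c|c}
& $\tmix(\varepsilon)$ & cutoff\\
\hline\hline
$A_{n-1}$ & $\frac1{2\pi^2}n^2\log n+O(n^2)$ & yes\\
\hline
$B_n$, $D_n$ & $\frac2{\pi^2}n^2\log n+O(n^2)$ & yes\\
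\hline
$I_2(m)$ & $O(m^2)$ & no
\end{tabular}
\end{center}

We have not determined the shape of $d(t)$ inside the window. For irreducible
groups of large rank, we expect it to approach the distance between two normal
distributions of variance one whose means differ by $\sqrt{\Theta(t)}$.

Lemma~\ref{lm:harnack} bounds the density pointwise when the walk starts from
$\nu$, but our passage from $\nu$ to the identity retains only the Hellinger
distance. For irreducible groups, is it true that
$\max_wf_t(w)\le\exp(Cre^{-\lambda t})$ for all $t\ge1/\lambda$?

Finally, Theorem~\ref{th:main} is stated in terms of ranks and Coxeter numbers
alone, while its proof uses the classification. It would be interesting to
find a uniform proof.

\end{document}
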